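\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Gaussian free field at the ice point]{The six-vertex model with domain wall boundary conditions. Gaussian free field fluctuations at the ice point}
\author{Claude}
\date{Autonomous unpublished manuscript}

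\begin{abstract}
We consider the six-vertex model with domain wall boundary conditions and equal weights, that is, uniformly random $N\times N$ alternating sign matrices. We prove that, as $N\to\infty$, the centered height function converges in the liquid region to the Gaussian free field whose covariance is the Dirichlet Green function of $-\nabla\cdot D^2\sigma(\nabla\fh)\nabla$. Here $\fh$ is the limit shape and $\sigma$ is the surface tension. The proof rests on an exact identity which expresses the covariances of square ice through a reversible random walk. We homogenize this walk, identify its diffusion matrix on a cylinder, and determine its behavior at the arctic curve from two further conservation laws.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

A configuration of the six-vertex model on an $N\times N$ piece of the square lattice is an orientation of the edges with two incoming and two outgoing arrows at each vertex. Under the \emph{domain wall boundary conditions} (DWBC) of Korepin \cite{K}, the external vertical arrows point inward and the external horizontal arrows point outward. The six vertex types carry weights $a,a,b,b,c,c$, and the phase is governed by $\Delta=(a^2+b^2-c^2)/(2ab)$. Izergin's determinant \cite{I} has led to the large $N$ asymptotics of the partition function for $|\Delta|<1$ in \cite{BF}, for $\Delta<-1$ in \cite{BL}, and on the critical line $\Delta=-1$ in the paper of Bleher and Bothner \cite{BB}. We are concerned with the random configuration itself, at the \emph{ice point} $a=b=c$. There $\Delta=\frac12$ and all configurations are equally likely.

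A \emph{height function} is an integer function $H$ on a subset of $\Z^2$ such that $H(x+e_j)-H(x)\in\{0,1\}$ for $j=1,2$. The sites $x$ are the faces of the original lattice, and the increments encode the arrows. Configurations with DWBC correspond to the height functions on $\{0,\dots,N\}^2$ which equal $\min(x_1,x_2)$ on the boundary. These are the corner sums of the alternating sign matrices of order $N$. Let $H_N$ be a uniformly random such function.

Let $S=(0,1)^2$ be the set of non-extreme slopes. Lammers and Tassy \cite[Theorems 4.10, 4.13, 13.16]{LT} proved the following. There is a continuous convex function $\sigma$ on $\overline S$, the \emph{surface tension}, which is strictly convex on $S$. If a lattice domain $\Lambda$ approximates a fixed rectangle dilated by $R$, and $f=s\cdot x+o(R)$ with $s\in S$ are admissible boundary values, then the number $Z(f)$ of height functions on $\Lambda$ extending $f$ satisfies
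\begin{equation}\label{free}
\log Z(f)=-|\Lambda|\sigma(s)+o(R^2).
\end{equation}
Moreover $N^{-1}H_N(Nx)$ converges uniformly to the unique minimizer $\fh$ of $\int\sigma(\nabla\fh)$ with boundary values $\min(x_1,x_2)$, and a deviation of fixed size has probability at most $e^{-cN^2}$.

The \emph{limit shape} $\fh$ was recently computed by Bufetov and Obukhov \cite{BO}. We only use the fact that $\nabla\fh\in\partial S$ outside the arctic curve of Colomo and Pronko \cite{CP}, which touches the boundary of the unit square at the four midpoints of its sides; see \cite{Ag1} and \cite[Theorem 1.1]{BO}. Our first theorem is needed to define the limiting field.

\begin{theorem}\label{theo1}
The surface tension is of class $C^2$ on $S$, and its Hessian $D^2\sigma$ is positive definite there.
\end{theorem}

For such an integrand, De Silva and Savin \cite[Theorem 4.1]{DS} proved that $\nabla\fh$ is continuous in the open unit square, as a map into $\overline S$ with $\partial S$ collapsed to a point. Hence the \emph{liquid region} $\cD=\{x:\nabla\fh(x)\in S\}$ is open, $\fh\in C^1(\cD)$, and $\nabla\fh$ approaches $\partial S$ at every point of $\partial\cD$ other than the four midpoints. For $\psi\in C_c^\infty(\cD)$ put
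\begin{equation}\label{green}
\mathsf G(\psi)=\sup_{\zeta\in C_c^\infty(\cD)}\Big(2\int\psi\zeta-\int\nabla\zeta\cdot A\nabla\zeta\Big),\qquad A(x)=D^2\sigma\big(\nabla\fh(x)\big).
\end{equation}
This is the quadratic form of the Dirichlet Green function of $-\nabla\cdot A\nabla$ in $\cD$. Our main result is the following.

\begin{theorem}\label{theo2}
For every $\psi\in C_c^\infty(\cD)$ we have $\mathsf G(\psi)<\infty$, and as $N\to\infty$ the random variable
\begin{equation}\label{stat}
G_\psi=\frac1{N^2}\sum_{x}\psi\Big(\frac xN\Big)\big(H_N(x)-\E H_N(x)\big)
\end{equation}
converges in distribution to the centered normal law with variance $\mathsf G(\psi)$. Also $\Var G_\psi\to\mathsf G(\psi)$.
\end{theorem}

{\it Remark.} By linearity the convergence holds jointly for finitely many test functions. Thus $H_N-\E H_N$, with no rescaling of the height, converges to the Gaussian free field in $\cD$ with stiffness $A$ and zero boundary values. The equality of the weights is essential in Section \ref{sec3}. We do not treat other weights, in particular not those of \cite{BB}.

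\smallskip

For dimer models a limit of this form was predicted by Kenyon and Okounkov \cite{KO}. For the interacting six-vertex model with DWBC it was proposed and tested numerically by Granet, Budzynski, Dubail and Jacobsen \cite{GBDJ}. It is known for the Aztec diamond, which is the determinantal case $\Delta=0$; see \cite{BG}. Away from $\Delta=0$ the Gaussian free field has been obtained around planar profiles: for weakly interacting dimers in \cite{GMT}, for the slope zero six-vertex measure with $-1\le\Delta\le-\frac12$ in \cite{DKLM}, and then in finite domains in \cite{ADHLM}. For DWBC with $\Delta\neq0$, the fluctuation theorems known to us concern the edge of the liquid region, for instance the GUE corners process \cite{GL} and the Airy line ensemble \cite{Li}.

Our scheme of proof is that of Naddaf and Spencer \cite{NS}, who homogenized the Helffer--Sj\"ostrand representation \cite{HS} of real valued gradient fields. The main new point is that square ice has a representation of this kind, although its heights are integers. It is built from the tower moves of Luby, Randall and Sinclair \cite{LRS} by means of a discrete Bochner identity, a device used for particle systems in \cite{BCDP}. The signed conservation laws in Section \ref{sec3} are closely related to the irreversible dynamics of Borodin and Bufetov \cite{BoB}. We also use cluster swapping, due to Sheffield \cite{Sh}. We need a local law, as Aggarwal did for lozenge tilings \cite{Ag2}, and we prove it by a different method.

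Section \ref{sec2} collects known facts. The random walk representation is derived in Section \ref{sec3} and the local law in Section \ref{sec4}. Sections \ref{sec5} and \ref{sec6} contain the homogenization, and Theorem \ref{theo1} is proved in Section \ref{sec7}. The last three sections deal with the boundary of the liquid region and prove Theorem \ref{theo2}.

\section{Preliminaries}\label{sec2}

We write $B_R(x)$ for the lattice box of radius $R$ about $x$, and $B_R=B_R(0)$. From now on $c,C$ denote positive constants. An event holds \emph{with overwhelming probability} (w.o.p.) if the probability of its complement decays faster than any power of the scale parameter.

Together with $H$ we use
\[
h(x)=2H(x)-x_1-x_2,
\]
which changes by $\pm1$ between neighbors. The words \emph{higher}, \emph{lower} and \emph{local minimum} always refer to $h$. A partially defined $H$ extends to $\Z^2$ exactly when $h$ is $1$-Lipschitz for the $\ell^1$ distance.

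A random height function is \emph{Gibbs} in a set of \emph{free} sites if it is conditionally uniform there, given its values at the other, \emph{fixed}, sites. A box $B_R(x)$ is $(s,\eta)$-\emph{flat} if $H(y)-s\cdot y$ oscillates by at most $\eta R$ on its boundary. If $s$ lies in a compact subset of $S$ and $\eta$ is small, the extension property allows any given finite pattern at the center of a sufficiently large $(s,\eta)$-flat box.

Let $D=H-H'$ be the difference of two height functions. An \emph{$m$-cluster} is a connected component of $\{D\ne m\}$. To \emph{flip} it is to replace $(H,H')$ by $(H'+m,H-m)$ on it. The result is a pair of height functions with the same $m$-clusters, and $D$ becomes $2m-D$ on the flipped cluster. Flipping the clusters that meet the fixed sites with $D>m$ gives
\begin{equation}\label{exch}
Z(f)Z(f')\le Z\big(f\wedge(f'+m)\big)\,Z\big((f-m)\vee f'\big).
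\end{equation}
In particular, the probability of seeing a given pattern at height $k$ is log-concave in $k$.

The uniform measures satisfy the FKG inequality, and they increase stochastically with the fixed values. If the site $x$ is fixed, revealing $H$ along a path from $x$ to $y$ and applying Azuma's inequality, as in \cite{CEP}, gives
\begin{equation}\label{azuma}
\PP\big(\pm(H(y)-\E H(y))\ge t\big)\le e^{-2t^2/|y-x|_1}.
\end{equation}

Sheffield \cite[Chapter 6 and Theorem 9.1.1]{Sh} proved that for each $s\in S$ there is exactly one translation invariant ergodic Gibbs measure $\mu_s$ of slope $s$ on height functions modulo constants. Any limit of uniform measures on tori with slopes tending to $s$ satisfies \eqref{azuma}, so all its ergodic components have slope $s$, and it equals $\mu_s$. Hence $\mu_s$, normalized by $H(0)=0$, satisfies the FKG inequality and \eqref{azuma}. The same argument shows that $\mu_s$ is continuous in $s$.

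Comparison with $\mu_s$ shows that flatness propagates inward. If $|H-s\cdot x|\le\eta R$ at the fixed sites of a domain of diameter $O(R)$, then $|H-s\cdot x|\le2\eta R$ throughout, except with probability $Ce^{-R/C}$, where $C=C(\eta)$.

\section{Tower moves and the random walk representation}\label{sec3}

Fix a finite set $V$ of free sites and the values at the fixed sites. A \emph{tower} $T$ is a horizontal or vertical segment of free sites. It is \emph{low} in $H$ if $h$ is monotone along $T$ and $h(y)>h(x)$ for all neighbors $x\in T$, $y\notin T$. It is \emph{high} if $h$ is monotone along $T$ and $h(y)<h(x)$ for all such $x,y$. In either case it is \emph{active}. The \emph{move} $H\mapsto H^T=H+1_T$ turns a low tower into a high one.

Let $x_T$ be the lowest site of $T$. The \emph{root} of a low tower is its highest site, and the root of a high tower is its lowest site. Put $\gamma_T=2$ if $|T|=1$, put $\gamma_T=1$ otherwise, and let $m_T=\gamma_T|T|$.

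Suppose that a site has exactly one lower neighbor. Then that neighbor has at most one lower neighbor, which lies straight ahead. Therefore a free site with exactly one lower neighbor is the root of exactly one low tower, unless the descent from it reaches a fixed site. In the latter case we call the site \emph{blocked}. The same holds with high and low exchanged.

A \emph{state} is a pair $(H,T)$ with $T$ low in $H$, and a \emph{form} is a function of the state. For forms $u,w$ and functions $F(H)$ define
\[
\langle u,w\rangle=\E\sum_{T\text{ low}}m_T\,u(H,T)w(H,T),\qquad dF(H,T)=\frac{F(H^T)-F(H)}{|T|}.
\]
The adjoint of $d$ is
\[
d^*u(H)=\sum_{T\text{ high}}\gamma_T\,u(H-1_T,T)-\sum_{T\text{ low}}\gamma_T\,u(H,T).
\]
The operator $-d^*d$ generates the \emph{tower dynamics} of \cite{LRS}, in which an active tower moves at rate $\gamma_T/|T|$.

Two distinct low towers are disjoint, or nested, or they meet only at their common lowest site. Accordingly they lie on a short cycle of moves, which we call a \emph{cell}. The \emph{curl} of $u$ on a cell is the sum of $\pm|T|u$ around it, so that $\curl dF=0$. We list the cells and assign them weights $w$. Moves are labeled $1,2,\dots$, and $u_i,\gamma_i$ are the corresponding values.

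\begin{itemize}
\item \emph{Squares.} Moves $1,2$ raise disjoint low towers of lengths $p,q$. Moves $1',2'$ raise the same towers after the other one has been raised. Then
\[
\curl u=p(u_1-u_{1'})-q(u_2-u_{2'}),\qquad w=\frac{\gamma_1\gamma_2}{pq}.
\]
\item \emph{Triangles.} Move $3$ raises a tower of length $p+q$, move $1$ raises its lowest $p$ sites, and move $2$ then raises the rest. Then
\[
\curl u=pu_1+qu_2-(p+q)u_3,\qquad w=\frac{\gamma_1\gamma_2}{pq}.
\]
\item \emph{Kites.} Moves $1,2$ raise low towers of lengths $p,q\ge2$ which meet only at their lowest site. Moves $1',2'$ raise what remains of each tower after the other one has been raised. Then
\[
\curl u=pu_1+(q-1)u_{2'}-qu_2-(p-1)u_{1'},\qquad w=\frac1{pq}.
\]
We also include the mirror images of these cells, spanned by two high towers which meet only at their highest site.
\end{itemize}

All sums over cells or over pairs of states are divided by the number of configurations. Define the quadratic form $\cQ$ and the symmetric operator $\cA$ by
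\begin{equation}\label{defQ}
\cQ(u)=\langle u,\cA u\rangle=\E(d^*u)^2+\sum_{\text{cells}}w\,(\curl u)^2.
\end{equation}
Since $\curl d=0$, we have $\cA d=dd^*d$ and $d^*\cA=d^*dd^*$.

\begin{proposition}\label{HSprop}
There are conductances $c(\xi,\xi')\ge0$ on the pairs of states and a form $\kappa\ge0$ such that
\begin{equation}\label{dirichlet}
\cQ(u)=\cQ^\circ(u)+\langle\kappa,u^2\rangle,\qquad \cQ^\circ(u)=\sum_{\{\xi,\xi'\}}c(\xi,\xi')\big(u(\xi)-u(\xi')\big)^2.
\end{equation}
In a square $c(1,1')=\gamma_1\gamma_2\,p/q$. In a triangle $c(1,3)\ge p/q$ and $c(2,3)\ge q/p$. If $z$ is adjacent to a fixed site, then $\kappa(H,\{z\})\ge1$.
\end{proposition}

\begin{proof}
In $\E(d^*u)^2$, the coefficient of $2u_iu_j$ for two distinct moves is $\gamma_i\gamma_j$ if they start at the same configuration or end at the same configuration. It is $-\gamma_i\gamma_j$ if one move follows the other, and zero otherwise.

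Every pair of the first kind is compensated by the cell it spans. A square cancels the coefficients of $(1,2)$ and $(1',2')$, and a kite cancels that of $(1,2)$. A triangle changes the coefficient of $(1,3)$ to $\gamma_1-\gamma_1\gamma_2(p+q)/q\le-p/q$, and similarly for $(2,3)$.

The cells contribute positive coefficients only to consecutive pairs. Squares and triangles contribute exactly $\gamma_i\gamma_j$, and kites contribute less than $1$. A consecutive pair lies in at most one cell. Indeed, the cell is determined by the union of the two towers. This union is disconnected for a square and a monotone segment for a triangle, and for a kite it is a path with an interior minimum or maximum.

Thus all off-diagonal coefficients are nonpositive, and \eqref{dirichlet} holds with $\kappa=\cA1$. The constant form $1$ is $d\Phi$, where $\Phi=\sum_{x\in V}H(x)$. Hence $\kappa=dd^*1$, and it remains to see that $d^*1$ is an increasing function of $H$. Counting towers by their roots gives
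\[
d^*1=-\frac12\sum_{x\in V}\sum_{y\sim x}\big(h(y)-h(x)\big)+b_+-b_-,
\]
where $b_+$ counts the blocked sites with one lower neighbor and $b_-$ those with one higher neighbor. Up to a constant, the first term is the sum of $H(x)$ over the edges from a free site $x$ to a fixed site. A site counted by $b_+$ is at its largest admissible height, so it is still counted when $H$ increases. Thus $b_+$ is increasing, and likewise $b_-$ is decreasing.
\end{proof}

So $-\cA$ generates a reversible random walk on the states, killed at rate $\kappa$. We call pairs with positive conductance \emph{edges}, and write $\nabla u$ for the difference along an edge. A \emph{square edge} joins $(H,T)$ to $(H^{T'},T)$. All other edges, and all cells other than squares, are called \emph{local}. We write $\cQ_B$ for the part of $\cQ^\circ$ coming from edges whose two states have their towers in $B$.

A local edge or cell containing the move $(H,T)$ is determined by a second tower, which passes through an end of $T$ or through a neighbor of an end. Suppose all active towers have length at most $\ell$. Then there are $O(\ell)$ such edges and cells, and their conductances, as well as the numbers $w(p+q)^2$, are $O(\ell)$. Consequently, for any function $F$,
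\begin{equation}\label{crude}
\sum_{\text{local edges}}c\,(\osc F)^2+\sum_{\text{local cells}}w(p+q)^2(\osc F)^2\le C\ell^3\|dF\|^2,
\end{equation}
where the oscillation is taken over the configurations involved.

\begin{lemma}\label{gap}
The tower dynamics preserves increasing functions. Its mixing time, and hence its inverse spectral gap, is at most $C|V|^4$.
\end{lemma}

\begin{proof}
This is the argument of \cite{LRS}. For small $\varepsilon$ the matrix $1-\varepsilon\cA$ is nonnegative, so the kernel $1-\varepsilon d^*d$ is monotone. Let $H'\le H$ be distinct. Among the sites where they differ, the lowest one in $H'$ is a local minimum $z$ of $H'$. Remove the move at $z$ from the kernel of $H'$, couple the two kernels monotonically, and restore the move from the mass on which both chains stay put.

Under this coupling $\Phi(H)-\Phi(H')$ is a supermartingale, because $d^*d\Phi$ is increasing. It takes values in $[0,|V|^2]$, and it decreases by one at rate at least $2$ until it vanishes. The expected coupling time is therefore $O(|V|^4)$.
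\end{proof}

Let $\E G=0$, solve $d^*dF=G$, and put $u_G=dF$. Then $d^*u_G=G$ and $\cA u_G=dG$. We obtain the desired representation:
\begin{equation}\label{HS}
\Var G=\cQ(u_G)=\max_u\big(2\langle dG,u\rangle-\cQ(u)\big),\qquad \E(G-d^*u)^2\le\cQ(u_G-u).
\end{equation}
By Lemma \ref{gap}, $\|u_G\|_\infty\le C|V|^4\|G\|_\infty$. All forms on finite domains used below are polynomially bounded in this way. We may therefore discard the complements of overwhelming events, and also all configurations within a bounded number of moves from them. We do so without further comment, and omit the resulting negligible errors.

We next record three conservation laws. Let $\tau_0=1$. For $k=1,2$ let $\tau_k(H,T)=\pm1$ if $|T|\ge2$ and $h$ decreases along $T$ in the direction $\pm e_k$, and let $\tau_k(H,T)=0$ otherwise. If no site is blocked, counting by roots gives $-d^*\tau_k=\sum_xt_k(x)$, where
\[
t_0(x)=\frac12\sum_{y\sim x}\big(h(y)-h(x)\big),\qquad
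t_1(x)=\frac14\sum_{\varepsilon,\varepsilon'=\pm1}\varepsilon\big(h(x)-h(x+\varepsilon e_1)\big)\big(h(x+\varepsilon'e_2)-h(x)\big),
\]
and $t_2$ is obtained by exchanging the coordinates. Each term of $t_1$ belongs to a corner of a unit square. Suppose this square has bottom, top, left and right increments $\alpha,\alpha',\beta,\beta'$. Its four terms then add up to
\[
\tfrac14(\beta+\beta')(\alpha'-\alpha)=\tfrac14(\beta+\beta')(\beta'-\beta)=0.
\]
So each $t_k$ is the divergence of a bounded local current. For a function $\phi$ on the sites with finite support, summation by parts gives
\begin{equation}\label{current}
d^*\big(\phi(x_T)\tau_k\big)=\sum_x\nabla\phi(x)\cdot j_k(x),
\end{equation}
where $j_k$ is translation covariant and $|j_k(x)|$ is at most $C$ times one plus the number of active towers through $x$.

With DWBC no site is blocked, since $h$ is monotone along each side of the square. Let $J_i$ be the sum of $H$ over the free sites adjacent to the side $i\in\{\mathrm b,\mathrm t,\mathrm l,\mathrm r\}$ (bottom, top, left, right). Collecting the boundary terms, we find that up to additive constants
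\begin{equation}\label{ward}
d^*\tau_0=J_{\rm b}+J_{\rm t}+J_{\rm l}+J_{\rm r},\qquad d^*\tau_1=J_{\rm b}-J_{\rm t},\qquad d^*\tau_2=J_{\rm l}-J_{\rm r}.
\end{equation}
Finally, put
\[
v_k(s)=\E_{\mu_s}\sum_{T\text{ low},\ x_T=0}m_T\,\tau_k(H,T),\qquad v=v_0.
\]
These functions are continuous on $S$ by \eqref{azuma}. Also $|v_1|+|v_2|<v$, because local minima have positive density.

\section{The local law}\label{sec4}

\begin{proposition}\label{locallaw}
For each compact $\mathcal K\subset S$ and each $\delta>0$ there are $\eta,C>0$ with the following property. If $B_R$ is $(s,\eta)$-flat with $s\in\mathcal K$, and $x,\,x+te_j\in B_{R/2}$ with $t>0$, then the uniform measure in $B_R$ satisfies
\[
\PP\big(|H(x+te_j)-H(x)-s_jt|>\delta t\big)\le Ce^{-t/C}.
\]
\end{proposition}

We compare $H$ with a slightly tilted surface and rotate the direction of the tilt. Let $R\to\infty$. Let $H$ be uniform in $B_R$, given boundary values $s\cdot x+o(R)$ and given $H(0)=0$. Let $H'$ be independent, with law $\mu_{s-\delta e}$ and $H'(0)=0$. Here $\delta$ is small and fixed, and the unit vector $e$ may depend on $R$. With probability tending to one,
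\[
D=H-H'=\delta\,e\cdot x+o(R)\qquad\text{in }B_R.
\]
A path is \emph{positive} if $D\ge1$ on it. Let $\Lambda$ be a lattice polygon within bounded distance of the rectangle
\[
|e\cdot x|\le\varrho R,\qquad R/4\le e^\perp\cdot x\le R/2,
\]
where $e^\perp$ is either unit normal to $e$. We call $e\cdot x=\varrho R$ its right side and $e\cdot x=-\varrho R$ its left side.

\begin{lemma}\label{finger}
If $\varrho$ is small enough, then with probability tending to one every positive path in $\Lambda$ between the two short sides is joined to the right side by a positive path.
\end{lemma}

\begin{proof}
Let $f,f'$ be the values of $H,H'$ on $\partial\Lambda$. For an integer function $g$ on $\partial\Lambda$ put
\[
Y(g)=\frac{Z(f+g)Z(f'-g)}{Z(f)Z(f')}.
\]
A \emph{right arc} is an arc of $\partial\Lambda$ which contains the right side and misses the left side.

\emph{Step 1.} Suppose that a component of $\{D\ge1\}$ in $\Lambda$ meets both short sides but not the right side. Let $W$ be the component of its complement which contains the right side. Both $W$ and $\Lambda\setminus W$ are connected, so $I=W\cap\partial\Lambda$ is a right arc. On every edge leaving $W$, we have $D=0$ inside and $D=1$ outside.

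Flip the $0$-clusters that meet $I$, and then the $1$-clusters that meet $I$. All these clusters lie in $W$. The map is injective, and it changes the boundary values to $(f+1_I,f'-1_I)$. Hence the conditional probability of the bad event, given $f$ and $f'$, is at most $\sum_IY(1_I)$, where the sum runs over right arcs.

\emph{Step 2.} Take any extensions $H,H'$ of $f,f'$ which are within $o(R)$ of their planes. There are $n\sim\delta\varrho R$ even integers $m_1<\dots<m_n$ between the values of $D$ on the left and on the right side. Remove the component of $\{D\le m_i\}$ containing the left side, and let $W_i$ be the remaining component containing the right side. The sets $W_i$ decrease, and $I_i=W_i\cap\partial\Lambda$ are right arcs.

Let $g=\sum1_{W_i}$. On every edge the increment of $g$ is zero or equals that of $D$. So $H-g$ and $H'+g$ are height functions. Both are within $o(R)$ of planes of slope $s-\delta e/2$, and \eqref{free} gives
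\[
\log Y(-g)=\tfrac12\varrho R^2\big(\sigma(s)+\sigma(s-\delta e)-2\sigma(s-\delta e/2)+o(1)\big).
\]
Repeated use of \eqref{exch} gives $Y(-g)\le\prod_iY(-1_{I_i})$. By strict convexity there is a right arc $I'$ with $Y(-1_{I'})\ge e^{c_0R}$, where $c_0>0$ does not depend on $\varrho$. By \eqref{exch} again,
\[
Y(1_I)\,Y(-1_{I'})\le Y(1_{I\setminus I'})\,Y(-1_{I'\setminus I}).
\]
Each of the sets $I\setminus I'$ and $I'\setminus I$ consists of at most one arc in each short side. There are polynomially many such sets $E$. It therefore suffices to prove that
\begin{equation}\label{surgery}
\E\Big[\frac{Z(f\pm1_E)}{Z(f)};\ H=s\cdot x+o(R)\text{ outside the interior of }\Lambda\Big]\le e^{C\varrho R},
\end{equation}
and the same for $H'$, with $C$ independent of $\varrho$.

\emph{Step 3.} The left side of \eqref{surgery} is the number of pairs of an outer and an inner height function which differ by $\pm1_E$ on $\partial\Lambda$, divided by the number of configurations. At the cost of a factor $2$, we may assume that the inner function is also within $o(R)$ of the plane. Such a pair defines an arrow configuration which satisfies the ice rule except at one source and one sink for each arc of $E$.

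Fix such an arc and a site $x_0$ on it. Consider the sites $x$ with
\[
H(x)-H(x_0)-\varepsilon\cdot(x-x_0)\ge-C_1\varrho R\qquad\text{for all }\varepsilon\in\{0,1\}^2.
\]
The four vectors $s-\varepsilon$ lie in the four open quadrants. So for large $C_1$ this set contains a neighborhood of the arc and has diameter $O(\varrho R)$. Across its boundary $h$ decreases, and hence the arc is surrounded by a directed circuit of arrows. The circuit has length $O(\varrho R)$, since each function $H-\varepsilon\cdot x$ is monotone in both coordinates away from the arc.

From the source, follow arrows in two fixed perpendicular directions. The ice rule permits this until the circuit or the sink is reached. Do the same backward from the sink. This yields a directed path of length $O(\varrho R)$ from the source to the sink, and reversing it restores the ice rule. For small $\varrho$, these paths avoid each other, the origin and $\partial B_R$. We have constructed a map into the set of configurations which is at most $e^{C\varrho R}$ to one. This proves \eqref{surgery}.
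\end{proof}

\begin{proof}[Proof of Proposition \ref{locallaw}]
We may assume that $\delta$ is small. In the setting above, we claim that for large $r_0=r_0(\delta)$ and large $R$ there are no points $y^\pm$ on the axes with $r_0\le|y^\pm|=o(R)$ and
\begin{equation}\label{twosided}
\E H(y^+)\ge s\cdot y^++4\delta|y^+|,\qquad \E H(y^-)\le s\cdot y^--4\delta|y^-|.
\end{equation}
Suppose that there are, and let $e=(\cos\theta,\sin\theta)$. By \eqref{azuma}, $D(y^+)\ge1$ and $D(y^-)\le-1$ with probability close to one. A $0$-cluster which does not reach $\partial B_R$ can be flipped. So with probability close to one the clusters of both points reach $\partial B_R$.

The cluster of $y^+$ either enters the region where $e\cdot x$ exceeds the error $o(R)$, or it crosses one of the two rectangles of Lemma \ref{finger}. In both cases it contains the site $P_\theta$ nearest to $Re/2$, up to a small probability. The cluster of $y^-$ prevents positive loops from winding around $y^-$.

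Fix a value of $\arg(y^+-y^-)$. Let $A_k(\theta)$ be the event that there is a positive path from $y^+$ to $P_\theta$, avoiding $y^-$, along which $\arg(x-y^-)$ continues to a value within $\pi/2$ of $\theta+2\pi k$. We have shown that for every $\theta$, exactly one of these events occurs with probability at least $19/20$.

The events $A_k(\theta)$ increase in $(H,-H')$. Suppose each had probability at most $2/3$. Then they could be split into two groups whose unions both have probability at least $\frac13-\frac1{20}$. By the FKG inequality, two of them would occur together with probability greater than $1/20$. Hence there is a unique $k(\theta)$ with $\PP(A_{k(\theta)}(\theta))>2/3$.

Now fix $R$. The measure $\mu_{s-\delta e}$ is continuous in $\theta$, and with high probability $D\ge1$ near $P_\theta$. Therefore $k(\theta)$ is locally constant. But $k(\theta+2\pi)=k(\theta)-1$. This contradiction proves the claim. The argument also applies when $s$ is replaced in \eqref{twosided} by a sequence converging to it.

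By compactness, the claim holds uniformly in $s\in\mathcal K$, with $o(R)$ replaced by $\eta'R$ for some $\eta'>0$. Take $\eta$ much smaller than $\delta\eta'$. Then the case $t\ge\eta'R/4$ follows from the propagation of flatness.

For smaller $t$, put $g(i)=H(x+ie_j)-H(x)-s_ji$ and suppose that $g(t)\ge12\delta t$. For large $t$ there is an $i$ with $g(i)\ge5\delta t$ and $g(t)-g(i)\ge5\delta t$. Then also $i,\,t-i\ge5\delta t$. Condition on $H$ at $z=x+ie_j$ and on $\partial B_{R/4}(z)$. Except with probability $Ce^{-R/C}$ the claim applies around $z$, so one of the two increments exceeds its conditional mean by at least $\delta t$. By \eqref{azuma} and a union bound over $i$, the probability of this is at most $Ce^{-t/C}$. The other sign is treated in the same way. It remains to rename $12\delta$.
\end{proof}

Fix $\mathcal K$, take $\delta$ small compared with its distance to $\partial S$, and take the corresponding $\eta$. We call a box \emph{flat} if it is $(s,\eta)$-flat for some $s\in\mathcal K$. By Proposition \ref{locallaw}, a site in the middle half of a large flat box is, with probability at least $\frac12$, the center of a box of bounded size into which a given pattern can be inserted. So every given pattern occurs there with probability at least $c$.

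Let $r(x)$ be the least integer $r\ge r_1$, for a large constant $r_1$, with the following three properties:
\begin{itemize}
\item $B_r(x)$ is flat;
\item $B_{r/8}(x)$ contains a local minimum;
\item $B_{r/8}(x)$ contains all active towers through $x$.
\end{itemize}
A function of the increments of $H$ is \emph{tame} if it is determined in $B_{Cr^*}$ and bounded by $(Cr^*)^C$, where $r^*=\max_{|y|\le C}r(y)$. A sequence of random height functions is \emph{regular at scale $L$ with slope} $s\in\mathcal K$ if it is Gibbs in $B_{8L}$ and this box is $(s,o(1))$-flat w.o.p.

\begin{corollary}\label{LLN}
For a regular sequence, $\PP(r(x)>n)$ decays faster than any power of $n$, uniformly in $x\in B_{2L}$ and $n\le L$. The law of $H$ seen from a uniform site of $B_L$ converges to $\mu_s$. The average over $B_L$ of the translates of a tame function $g$ equals $\mu_s(g)+o(1)$ w.o.p.
\end{corollary}

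\begin{proof}
By Proposition \ref{locallaw}, boxes which are not flat and long towers are exponentially rare. To find a local minimum in $B_{n/8}(x)$, cut this box into boxes of side $\sqrt n$, which are independent given their boundaries. This proves the first assertion.

Any limit of the law seen from a uniform site is Gibbs and translation invariant. By Proposition \ref{locallaw} its ergodic components have slope $s$, so it equals $\mu_s$.

For the last assertion, truncate $g$ at $r^*\le L^\alpha$ with $\alpha$ small. Apply the second assertion, conditionally, to the central parts of a grid of boxes of side $\sqrt L$, and use Hoeffding's inequality. A bounded number of shifted grids covers $B_L$.
\end{proof}

By Proposition \ref{locallaw} and the convergence to $\fh$, the function $H_N$ is regular at scale $\sqrt N$ around $Nx$, with slope $\nabla\fh(x)$, wherever $\fh$ is $C^1$ with gradient in $S$. This holds locally uniformly in $x$.

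\section{Poincar\'e inequalities}\label{sec5}

We write $z$ for the tower $\{z\}$.

\begin{lemma}\label{localP}
Let $V$ have diameter at most $R$, and let $\Gamma\subset V$ be connected with $|\Gamma|\ge2$. Suppose that for all neighbors $z,z'\in\Gamma$,
\begin{equation}\label{linked}
\PP\big(z\text{ is low in }H,\ z'\text{ is low in }H^z\big)\ge c.
\end{equation}
Then for every form $u$ there is a number $u_0$ such that
\[
\E\sum_{T\text{ low},\ x_T\in\Gamma}\big(u(H,T)-u_0\big)^2\le CR^C\cQ^\circ(u).
\]
\end{lemma}

\begin{proof}
A triangle joins $(H,T)$ to $(H,x_T)$ with conductance at least $1/R$, so it suffices to treat single sites. Let $\pi_z(k)$ be the probability that $z$ is low and $h(z)=k$. Let $u_z(k)$ be the mean of $u(H,z)$ on this event. On this event the square edges contain the tower dynamics in which $z$ and its neighbors are fixed. By Lemma \ref{gap}, we may replace $u(H,z)$ by $u_z(k)$.

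Let $\pi_{zz'}(k)$ be the probability of the event in \eqref{linked} with $h(z)=k$. On this event a triangle joins $(H,z)$ to $(H^z,z')$ through the tower $\{z,z'\}$. Hence
\begin{equation}\label{step}
\pi_{zz'}(k)\big(u_z(k)-u_{z'}(k+1)\big)^2\le CR^C\cQ^\circ(u).
\end{equation}
There is a level $k_0$ with $\pi_{zz'}(k_0)\ge c/R$. Given a local minimum at height $k$, the function $h-k$ decreases stochastically in $k$. Thus $\pi_{zz'}(k)/\pi_z(k)$ is nonincreasing in $k$, and $\pi_{zz'}(k)/\pi_{z'}(k+1)$ is nondecreasing. It follows that
\[
\pi_{zz'}(k)\ge\frac cR\,\pi_z(k)\quad(k\le k_0),\qquad \pi_{zz'}(k)\ge\frac cR\,\pi_{z'}(k+1)\quad(k\ge k_0).
\]
The same holds with $z$ and $z'$ exchanged, for some level $k_0'$.

Both $\pi_z$ and $\pi_{z'}$ are unimodal by \eqref{exch}. So both are at least $c/R$ between $k_0$ and $k_0'$. Starting from any $(z,k)$, we can alternate between $z$ and $z'$ and move toward this interval. After the first step both probabilities are at least $c\pi_z(k)/R$, and by unimodality they remain so. Each step therefore has weight at least $cR^{-2}\pi_z(k)$ in \eqref{step}. This joins every $(z,k)$ to the mode of $\pi_z$, and the mode of $\pi_z$ to that of $\pi_{z'}$. Summing \eqref{step} along these paths proves the lemma.
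\end{proof}

Condition \eqref{linked} holds in the middle half of a large flat box. Given a form $u$, let $U(x)=u(H,z(x))$, where $z(x)$ is the local minimum nearest to $x$. Ties are broken in a translation invariant way. Put
\[
\Theta(x)=|\nabla U(x)|+\sum_{T\text{ low},\ x_T=x}|u(H,T)-U(x)|.
\]
Let $B$ be a box of side $L$, let $B^+$ be its $\sqrt L$-neighborhood, and let $\overline U_B(H)$ be the average of $U$ over $B$. Let $\cG$ be the event that
\[
\max_{B^+}r\le L^\alpha\qquad\text{and}\qquad\sum_{B^+}r^{C_2}\le CL^2.
\]
Here $C_2$ is a large constant and $\alpha$ is a small one. By Corollary \ref{LLN}, $\cG$ holds w.o.p. in all our applications.

\begin{proposition}\label{poincare}
If $H$ is Gibbs in $B^+$, then
\begin{align}
\E\,1_\cG\Big(L^{-2}\sum_{x\in B}\Theta(x)^{3/2}\Big)^{4/3}&\le CL^{-2}\cQ_{B^+}(u),\label{Pa}\\
\E\,1_\cG\sum_{T\text{ low},\ x_T\in B}m_T\big(u(H,T)-\overline U_B\big)^2&\le CL^2\cQ_{B^+}(u),\label{Pb}\\
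\big\|1_{\{H,H^T\in\cG\}}\,d\overline U_B\big\|^2&\le CL^{-2}\cQ_{B^+}(u).\label{Pc}
\end{align}
\end{proposition}

\begin{proof}
Lemma \ref{localP}, applied conditionally on the outside of $B_r(x)$, gives
\[
\E\big[\Theta(x)^2;\,r(x)=r\big]\le Cr^C\cQ_{B_r(x)}(u).
\]
Hence $X=1_\cG\sum_B\Theta^2r^{-C_3}$ satisfies $\E X\le C\cQ_{B^+}(u)$ for large $C_3$. H\"older's inequality gives \eqref{Pa} once $C_2\ge3C_3$.

The Sobolev inequality bounds the $L^6$ norm of $U-\overline U_B$ by the $L^{3/2}$ norm of $\nabla U$. Since $\sum_{x_T=x}m_T\le Cr(x)^2$, another use of H\"older's inequality gives \eqref{Pb}.

For \eqref{Pc}, consider a move $T$. If $x$ is farther than $L^\alpha$ from $T$, then $z(x)$ does not change, and $U(x)$ changes by the difference of $u$ along a square edge of conductance $2\gamma_T/|T|$. The numbers $n_z=\#\{x\in B:z(x)=z\}$ satisfy $\sum n_z^2\le C\sum r^4\le CL^2$. The Cauchy--Schwarz inequality then gives the required bound for these sites. There remain $O(L^{2\alpha})$ sites. Compare each of them with a site at distance $CL^\alpha$ from $T$, using $\Theta$ in both $H$ and $H^T$. Their total contribution is $O(L^{-4+C\alpha})\cQ_{B^+}(u)$.
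\end{proof}

By chaining overlapping boxes, \eqref{Pb} extends to a connected union of a bounded number of boxes of comparable size.

\section{The homogenized matrix}\label{sec6}

We use the method of correctors, as in \cite{KV,NS}. Under $\mu_s$ the network of states is stationary. Let $\mathcal H$ be the Hilbert space of translation covariant antisymmetric functions $\omega$ on its edges, where $\|\omega\|_s^2$ is the mean of $\sum c\,\omega^2$ per unit area. A \emph{corrector} $\chi(H,T)$ is a bounded translation covariant form which depends only on $T$ and on the increments of $H$ within a bounded distance of $x_T$. Let $\mathcal H_0\subset\mathcal H$ be the closure of the gradients of correctors. Define the symmetric matrix $\ba(s)$ by
\begin{equation}\label{cellproblem}
p\cdot\ba(s)p=\inf_\chi\big\|\nabla(p\cdot x_T+\chi)\big\|_s^2,\qquad p\in\mathbb R^2.
\end{equation}

Call $\omega\in\mathcal H$ \emph{closed} if it sums to zero around every finite cycle. Such an $\omega$ is the gradient of a form $u$, defined up to an additive constant on the finite modifications of $H$. Proposition \ref{poincare} involves only differences of $u$, so it applies to $\omega$. In particular $\nabla U$ is stationary and integrable, and its mean $p(\omega)$ satisfies $|p(\omega)|\le C\|\omega\|_s$. For the gradient in \eqref{cellproblem} we have $p(\omega)=p$. Hence $\ba(s)$ is positive definite.

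\begin{lemma}\label{closed}
If $\omega$ is closed and $p=p(\omega)$, then $\omega-\nabla(p\cdot x_T)\in\mathcal H_0$. Consequently $\|\omega\|_s^2\ge p\cdot\ba(s)p$.
\end{lemma}

\begin{proof}
First let $f$ be a bounded covariant form with $\nabla f\in\mathcal H$. We show that $\nabla f\in\mathcal H_0$. Let $f_n$ be the conditional expectation of $f$ given $T$ and the increments in $B_n(x_T)$, with $f_n=0$ if $|T|\ge n$. Let
\[
F=\sum_{n=n_0}^{n_0^2}a_nf_n,\qquad a_n\propto1/n,\qquad \sum a_n=1.
\]
Consider the square edge given by a move $T'$. If $T'$ lies inside $B_{n-1}(x_T)$, then $\nabla f_n$ is a conditional expectation of $\nabla f$, because the move preserves $\mu_s$. If $T'$ misses $B_n(x_T)$, then $\nabla f_n=0$. Tower lengths have exponential tails, so the remaining terms contribute at most $C\|f\|_\infty^2\sum na_n^2$ to the squared norm. This tends to zero as $n_0\to\infty$.

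The local edges have finite total conductance per unit area. So $\nabla F$ is bounded in $\mathcal H$. It converges to $\nabla f$ on each edge by martingale convergence, and hence weakly. Thus $\nabla f\in\mathcal H_0$.

Now let $\omega=\nabla u$ be closed. We may assume that $p=0$. Let $\overline U_R(H,T)$ be the average of $U$ over $B_R(x_T)$. Let $f_R$ be the form $u-\overline U_R$, truncated at $\pm R$ and multiplied by the indicator of $\cG$ for the box $B_{2R}(x_T)$. It is bounded and covariant.

The edges on which the indicator changes, together with the local edges involving a configuration outside $\cG$, have conductance smaller than any power of $R$. On the other edges $|\nabla f_R|\le|\omega|+|\nabla\overline U_R|$. The norm of the last term is bounded uniformly in $R$. Indeed, the change of $H$ is controlled by \eqref{Pc} and the change of $x_T$ by \eqref{Pa}. The additional tame factors which come from $T$ are removed by averaging over the position of $x_T$ in $B_{R/4}$.

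By the ergodic theorem and $p=0$, we have $u-\overline U_R=o(R)$ in probability, and a bounded shift of the center changes $\overline U_R$ by $o(1)$. A fixed move $T'$ also changes $\overline U_R$ by $o(1)$, since $\sum_z(u(H^{T'},z)-u(H,z))^2$ is almost surely finite. Thus $\nabla f_R\to\omega$ weakly, and $\omega\in\mathcal H_0$.
\end{proof}

\begin{proposition}\label{liminf}
For a sequence which is regular at scale $L$ with slope $s$, uniformly in the form $u$,
\begin{equation}\label{lower}
\frac{\cQ_{B_L^+}(u)}{|B_L|}\ge(1-o(1))\,p\cdot\ba(s)p,\qquad p=\frac1{|B_L|}\sum_{x\in B_L}\E\big[1_\cG\nabla U(x)\big].
\end{equation}
The matrix $\ba(s)$ is continuous in $s$.
\end{proposition}

\begin{proof}
Normalize the left side of \eqref{lower} to be $1$. View $\nabla u$ from a uniform site of $B_L$, and test it against local functions on the edges. By Corollary \ref{LLN}, a subsequence converges weakly to some $\omega\in\mathcal H$ with $\|\omega\|_s\le1$. The relations around finite cycles pass to the limit, so $\omega$ is closed. On the event $r(x)\le n$, the quantity $\nabla U(x)$ is a sum of $\nabla u$ along a locally determined path. By \eqref{Pa} it is uniformly integrable. Hence $p\to p(\omega)$, and Lemma \ref{closed} gives \eqref{lower}.

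The right side of \eqref{cellproblem} is an infimum of continuous functions of $s$, so it is upper semicontinuous. For lower semicontinuity let $s_n\to s$. Apply \eqref{lower} to $\mu_{s_n}$ and to $u=p\cdot x_T+\chi_n$, where $\chi_n$ is nearly optimal and $L=L_n$ grows fast enough.
\end{proof}

The matching upper bound is immediate. Let $\chi=(\chi_1,\chi_2)$ be nearly optimal in \eqref{cellproblem} for $p=e_1,e_2$. Let $\phi$ be a smooth function which varies on a scale at least $L$. By Corollary \ref{LLN}, the form
\begin{equation}\label{recovery}
u(H,T)=\phi(x_T)+\nabla\phi(x_T)\cdot\chi(H,T)
\end{equation}
has energy $\sum_x\nabla\phi\cdot\ba\nabla\phi$, up to an arbitrarily small relative error. If the slope varies continuously in space, we glue finitely many correctors by a partition of unity. By convexity of the energy, the same upper bound holds.

\section{The model on a cylinder -- proof of Theorem \ref{theo1}}\label{sec7}

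Theorem \ref{theo1} is contained in the following statement.

\begin{proposition}\label{cylinder}
We have $\sigma\in C^2(S)$ and $\ba=v^2D^2\sigma$. For $k=0,1,2$, the matrix $v_kD^2\sigma$ is the symmetric part of the distributional derivative of the continuous vector field $s\mapsto\mu_s(j_k)$.
\end{proposition}

\begin{proof}
It suffices to prove both identities along lines in the three directions $n=e_1,\,e_2,\,e_1+e_2$. Fix $s^0\in S$, and approximate it by slopes $s^L$ with denominator $L$. Consider the height functions for which $H-s^L\cdot x$ has the period $L(n_2,-n_1)$. Each \emph{row} $n\cdot x=i$ of the resulting cylinder has $L$ sites. Let $\overline H_i$ be the average of $H-s^L\cdot x$ over row $i$, and let $X_i=\overline H_{i+1}-\overline H_i$.

Give a long cylinder with free ends the weight $\exp(\beta L\sum X_i)$. By the extension property the transfer matrix is primitive. In the limit of infinite length we obtain a stationary Markov chain of rows modulo constants. This measure is Gibbs, is monotone, and satisfies \eqref{azuma}.

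Let $t_L(\beta)=\E X_0$. By \eqref{free} and the usual gluing of boxes \cite{CKP}, the free energy per site tends to $\max_t(\beta t-\sigma(s^0+tn))$. By strict convexity, $t_L(\beta)$ tends to the maximizer $t(\beta)$, which is continuous. We consider those $\beta$ for which $s=s^0+t(\beta)n$ lies in $S$. Every point of the line in $S$ arises in this way. The chain is then regular with slope $s$ at a scale proportional to $L$. Finally,
\[
t_L'(\beta)=L\Sigma,\qquad \Sigma=\sum_i\Cov(X_0,X_i).
\]

\emph{Step 1: the variance from the Markov chain.} We can write $X_i-t_L$ as a stationary martingale difference of variance $\Sigma$ plus $g_i-g_{i+1}$, where
\[
g_i=\lim_{l\to\infty}\E\big[\overline H_{i+l}-\overline H_i-lt_L\,\big|\,\text{row }i\big].
\]
Two row profiles with the same average differ by $O(L)$. By monotonicity, $g_i=O(L)$.

Let $M=L^{C_4}$ with $C_4$ large. Let $\varphi\in C_c^\infty(0,1)$ be nonzero with mean zero, and put $G=\sum\varphi(i/M)X_i$. Summation by parts gives
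\[
\sqrt{\Var G}=\Big(\Sigma\sum_i\varphi(i/M)^2\Big)^{1/2}+O(L).
\]
Given rows $0$ and $M$, compare with the uniform measure on a torus with the same total increment. This shows that the conditional mean of $\overline H_i$ is affine in $i$ up to $O(L)$. So the conditional mean of $G$ is $O(L)$. We will show that
\begin{equation}\label{cylvar}
\E\Var(G\mid\text{rows }0,M)=\frac ML\Big(\frac{v(s)^2}{n\cdot\ba(s)n}\int\varphi^2+o(1)\Big).
\end{equation}
The argument applies along any convergent sequence of $\beta$. It follows that $t_L'\to v^2/(n\cdot\ba n)$ locally uniformly. Since $\beta$ is the derivative of $\sigma(s^0+tn)$ at $t(\beta)$, we get $\partial_t^2\sigma(s^0+tn)=n\cdot\ba n/v^2$, as required.

\emph{Step 2: the walk is killed at the end of the cylinder.} We use \eqref{HS} with rows $0$ and $M$ fixed, and average over these rows. We claim that a box $B$ of side $cL$ at distance $L$ from row $0$ satisfies
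\begin{equation}\label{end}
\E\,\overline U_B^2\le L^C\cQ(u),
\end{equation}
with $C$ independent of $C_4$.

Place $c\sqrt L$ disjoint boxes of radius $R=\sqrt L$ with centers on row $0$. They are $(s,o(1))$-flat w.o.p., and they are independent given their boundaries. In one of them let $z_1,z_2,\dots$ be a lattice path which leaves the center perpendicularly to the row. With probability at least $c_1>0$, the function $h$ takes only two values on the twenty sites of the row nearest to the center. Let $C_5$ be a large constant. With probability at least $1-Ce^{-l_0/C}$, the boxes $B_{l/4}(z_l)$ for $l_0\le l\le R/4$ and the box $B_{C_5l_0}(z_1)$ are all flat. Fix $l_0$ large. Then with probability at least $c_1/2$, the boundary values of the upper half box satisfy the first condition and give conditional probability at least $\frac12$ to the second.

In that case \eqref{linked} holds in the half box along the path up to $z_{R/4}$, and in a box of radius $cR$ about this site. For $l\ge l_0$ this follows from flatness. For $l<l_0$, the extension property allows us to make $h$ two-valued in a strip along the path, by a modification inside $B_{C_5l_0}(z_1)$ which keeps the row unchanged.

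At least one of the half boxes has this property w.o.p. Since $\kappa\ge1$ at $z_1$, the number $u_0$ of Lemma \ref{localP} for this half box satisfies $u_0^2\le L^C\cQ(u)$, conditionally on the outside. Chaining with \eqref{Pb} proves \eqref{end}.

\emph{Step 3: proof of \eqref{cylvar}.} Chaining along the cylinder gives $\E\overline U_B^2\le C(M/L)\cQ(u)$ for all boxes of side $cL$ away from the ends, provided $C_4$ is large. We have
\[
dG=-\frac{\varphi'(n\cdot x_T/M)+o(1)}{ML}.
\]
Hence the maximizer $u$ in \eqref{HS} satisfies $\cQ(u)\le CM/L$. Along a subsequence, the mean of $(L/M)U$ over row $\lfloor My\rfloor$ converges weakly to a function $\phi(y)$. By \eqref{Pb} and Corollary \ref{LLN},
\[
\frac LM\langle dG,u\rangle\to-v\int\varphi'\phi=v\int\varphi\phi'.
\]
By \eqref{lower}, averaged over the position of the box, and by convexity,
\[
\liminf\frac LM\cQ(u)\ge n\cdot\ba n\int\phi'^2.
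\]
This gives the upper bound in \eqref{cylvar}. The lower bound follows from \eqref{recovery} with $\phi'=v\varphi/(n\cdot\ba n)$.

\emph{Step 4: the currents.} Let $\mathcal J_i$ be the sum of $n\cdot j_k$ over row $i$. Let $\phi$ be the indicator of rows $1,\dots,l'$. By \eqref{current}, $d^*(\phi\tau_k)=\mathcal J_0-\mathcal J_{l'}$. Pair this with $\overline H_l-\overline H_{-l}$. At fixed $L$, let $l'\to\infty$ and then $l\to\infty$. We obtain that $\sum_i\Cov(X_i,\mathcal J_0)$ equals the value of $v_k$ on the cylinder. On the other hand, this sum is the derivative in $\beta$ of $\E[n\cdot j_k]$. Integrating in $\beta$ and letting $L\to\infty$ gives
\[
\frac{d}{d\beta}\,n\cdot\mu_s(j_k)=v_k(s).
\]
Since $d\beta=n\cdot D^2\sigma\,n\,dt$, this is the second identity.
\end{proof}

\section{Harmonic functions in the liquid region}\label{sec8}

We regard $v_k$ and $\ba$ also as functions on $\cD$, by composition with $\nabla\fh$. Thus $\ba=v^2A$.

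\begin{lemma}\label{harmonic}
For $k=0,1,2$ we have $v_k\in W^{1,2}_{\rm loc}(\cD)$ and $\nabla\cdot A\nabla v_k=0$.
\end{lemma}

\begin{proof}
We first work in $S$. The matrix $P=\cof D^2\sigma$ is continuous, positive definite and divergence free. By Proposition \ref{cylinder} and the compatibility condition for symmetric gradients,
\[
\sum_{i,j}\partial_i\partial_j(v_kP_{ij})=0.
\]
In a small disc, solve $\sum P_{ij}\partial_i\partial_j\tilde v=0$ with the boundary values of $v_k$. The solution is continuous up to the boundary and lies in $W^{2,q}_{\rm loc}$ for all finite $q$; see \cite[Chapter 9]{GT}. Since $P$ is divergence free, $\tilde v$ satisfies the displayed equation too.

Hence $z=v_k-\tilde v$ is orthogonal to $\sum P_{ij}\partial_i\partial_j\zeta$ for compactly supported $\zeta$. As $z$ vanishes continuously on the boundary, a cutoff extends this to all $\zeta\in W^{2,q}\cap W^{1,q}_0$ with $q>2$. Solving $\sum P_{ij}\partial_i\partial_j\zeta=z$ gives $z=0$. So $v_k\in C^1(S)$, and $P\nabla v_k=\mathsf R\nabla w$ for some $w\in C^1(S)$, where $\mathsf R$ is the rotation by a right angle.

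In $\cD$ the function $\fh$ solves a locally uniformly elliptic Euler--Lagrange equation. So $\fh\in W^{2,2}_{\rm loc}$ and $\operatorname{tr}(AD^2\fh)=0$. For $2\times2$ matrices this implies $\mathsf R\,D^2\fh\,A\,\mathsf R^{T}=-AD^2\fh$. By the chain rule,
\[
A\nabla(v_k\circ\nabla\fh)=-\mathsf R\nabla(w\circ\nabla\fh),
\]
and the right side is divergence free.
\end{proof}

In particular $\nabla\cdot\ba\nabla(1/v)=0$, and for compactly supported $\phi$,
\begin{equation}\label{doob}
\int\nabla\phi\cdot\ba\nabla\phi=\int\nabla(v\phi)\cdot A\nabla(v\phi).
\end{equation}

\begin{lemma}\label{edge}
As $s\to\partial S$, we have $v(s)-\max(|v_1(s)|,|v_2(s)|)\to0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $s_1\to0$ and $s_1\le\min(s_2,1-s_2)$. We show that the towers with $\tau_1\ne1$ contribute $o(1)$ to $v$.

Local minima have density at most $s_1$. A tower of length $l$ with $\tau_1=-1$ requires $l-1$ consecutive horizontal increments of $H$ equal to $1$. By \eqref{azuma} this has probability at most $\min(s_1,e^{-c(l-1)})$. So these towers contribute $o(1)$.

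Next consider vertical towers on which $H$ is constant. On a large torus put $Y(i,j)=\min\{x_2:H(j,x_2)\ge i\}$. Then $g=Y(i,j)-Y(i,j+1)$ is the length of a vertical run of a level line of $H$. The pairs $(i,j)$ have density $s_2$, and $\E g=s_1/s_2\le1$. The admissible functions $Y$ are described by bounds on differences. The four functions theorem therefore gives \eqref{exch} for them as well, and the law of $g$ is log-concave. Such a law is dominated in the convex order by the geometric law with the same mean, so $\E g^3\le Cs_1/s_2$.

Each tower under consideration lies along such a run, so these towers contribute at most $s_2\E g^3\le Cs_1$. The remaining vertical towers are treated by a reflection, which replaces $s_2$ by $1-s_2$.
\end{proof}

Put $v^{\rm b}=v_1$, $v^{\rm t}=-v_1$, $v^{\rm l}=v_2$ and $v^{\rm r}=-v_2$.

\begin{lemma}\label{potential}
\emph{(i)} For each component $\cD'$ of $\cD$ and each side $i$, there is a side $i'\ne i$ with $\sup_{\cD'}v^{i'}/v=1$.

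\emph{(ii)} If $\phi\in W^{1,2}_{\rm loc}(\cD)$ and $v|\phi|\le C\min_i(v-v^i)$, then
\[
2\int v\psi\phi-\int\nabla\phi\cdot\ba\nabla\phi\le\mathsf G(\psi).
\]
\end{lemma}

\begin{proof}
Let $\eta_n\to1$ be cutoffs with values in $[0,1]$ which vanish near the four midpoints and satisfy $\int|\nabla\eta_n|^2\to0$. Let $E\subset\cD$ be a set on which $\nabla\fh$ stays in a compact subset of $S$. Then $A$ and $\ba$ are bounded on $E$, and $E\cap\operatorname{supp}\eta_n$ is relatively compact in $\cD$.

(i) Suppose not. By Lemma \ref{edge}, the positive function $z=v-v^i$ then tends to zero in $\cD'$ whenever $\nabla\fh\to\partial S$. So $\{z>\varepsilon\}$ is a set $E$ as above. Testing the equation $\nabla\cdot A\nabla z=0$ with $\eta_n^2(z-\varepsilon)_+$ shows that $(z-\varepsilon)_+$ is constant in $\cD'$. The constant is zero, because $z$ tends to zero at the boundary points other than the midpoints. As $\varepsilon$ is arbitrary, this contradicts $z>0$.

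(ii) We may assume that $\phi$ has finite energy. By Lemma \ref{edge}, $E=\{v|\phi|>\varepsilon\}$ is a set as above. Therefore
\[
\tilde\phi=\operatorname{sgn}(\phi)\,\big(\eta_n|\phi|-\varepsilon/v\big)_+
\]
has compact support in $\cD$. Since $1/v$ is $\ba$-harmonic, the Cauchy--Schwarz inequality shows that the energy of $\tilde\phi$ is at most that of $\eta_n\phi$ on $E$. The latter is at most the energy of $\phi$ plus $o(1)$. By \eqref{doob}, the asserted inequality holds for $\tilde\phi$. Let $n\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{The variance bound}\label{sec9}

From now on $H=H_N$. The walk is killed only near the four midpoints, where the local law does not apply. We use \eqref{ward} to show that it is nevertheless killed at the diffusive rate. We first need two estimates which hold in the whole square.

\begin{lemma}\label{apriori}
With overwhelming probability, all active towers have length at most $\ell=N^{3/5}$, and $\sum_{T\text{ active}}m_T\le CN^2$.
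\end{lemma}

\begin{proof}
Let $E_k$ be the number of $b$-vertices minus the number of $a$-vertices in row $k$. Give this row the weights
\[
a=\sin(\tfrac\pi3-t),\qquad b=\sin(\tfrac\pi3+t),\qquad c=\sin\tfrac{2\pi}3,
\]
and keep $t=0$ in the other rows. Izergin's formula \cite{I} is symmetric in the row parameters, so the partition function does not depend on $k$. For small $t$ this gives
\[
\E e^{tE_k/\sqrt3}\le e^{CNt^2}\,\E e^{tE_1/\sqrt3}.
\]
Here $E_1=\pm(2j-N-1)$, where $j$ is the position of the $c$-vertex in the first row. By Zeilberger's theorem \cite{Z}, the probability of $j$ is proportional to $\binom{N+j-2}{N-1}\binom{2N-1-j}{N-1}$. This law is symmetric, and its logarithm has second differences at most $-c/N$. So all $E_k$ are sub-Gaussian at the scale $\sqrt N$. Moving a horizontal tower of length $l$ changes $E_k$ in an adjacent row by $\pm2l+O(1)$. This proves the first assertion for horizontal towers, and vertical towers are symmetric.

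Let $\Xi=\sum(|T|-1)$, where the sum runs over active horizontal towers. Let the form $u$ be $\tau_1$ times the abscissa of the midpoint of $T$. Counting by roots,
\[
-d^*u=\sum_xx_1t_1(x)+\tfrac12\Xi=\tfrac12\Xi+O(N^2).
\]
Raising one site changes $\Xi$ by $O(\ell)$, so a move $T$ changes it by $O(\ell|T|)$. Put $y_0=N^{9/5}$. Let $F$ be the function of $\Xi$ which vanishes below $y$ and rises linearly to $1$ at $y+y_0$. For $y\ge CN^2$, the identity $\E[F\,d^*u]=\langle dF,u\rangle$ gives
\[
y\,\PP(\Xi\ge y+y_0)\le C\frac{N\ell}{y_0}\,y\,\PP(\Xi\ge y-y_0).
\]
Since $N\ell/y_0=N^{-1/5}$, iterating $N^{1/5}$ times proves the second assertion.
\end{proof}

For each side $i$ let $p_i=u_{J_i-\E J_i}$, in the notation of \eqref{HS}. By Lemma \ref{gap} and \eqref{ward},
\begin{equation}\label{exit}
p_i\ge0,\qquad \sum_ip_i=1,\qquad \cA p_i=dJ_i\ge0,\qquad d^*(\tau_1-p_{\rm b}+p_{\rm t})=0,
\end{equation}
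and likewise $d^*(\tau_2-p_{\rm l}+p_{\rm r})=0$. The form $p_i$ is the probability that the walk is killed at side $i$. We will use the elementary identity
\begin{equation}\label{cacc}
\cQ(gf)=\langle\cA f,g^2f\rangle+\sum_{\{\xi,\xi'\}}c(\xi,\xi')f(\xi)f(\xi')(\nabla g)^2,
\end{equation}
valid for any forms $f$ and $g$.

\begin{proposition}\label{coercive}
For each compact $K\subset\cD$ there is $C$ such that all polynomially bounded forms satisfy
\[
\E\sum_{T\text{ low},\ x_T\in NK}m_T\,u(H,T)^2\le CN^2\big(\cQ(u)+1\big).
\]
In particular $\Var G_\psi=O(1)$.
\end{proposition}

\begin{proof}
The last assertion follows from the first and \eqref{HS}. We may assume that $K$ lies in one component $\cD'$. By Lemma \ref{potential}(i) and $|v_k|<v$, one of $v_1/v$ and $v_2/v$ is not constant in $\cD'$; say the first. Choose $\psi\in C_c^\infty(\cD')$ with
\[
\int v\psi=0,\qquad \int v_1\psi=1.
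\]
Enlarge $K$ to a connected finite union of squares containing its support. Write $\psi$ also for the bounded form $N^2dG_\psi$, whose curl vanishes.

Let $\overline U$ be the average of $U$ over one of the squares of $NK$. By \eqref{Pb} it suffices to bound $\E\overline U^2$. If no bound holds, we may normalize so that along a sequence
\[
\E\overline U^2=1,\qquad \cQ(u)\le\varepsilon^2,\qquad \varepsilon\to0,\qquad \varepsilon\ge1/N.
\]
Consider the forms $g(H,T)=|\overline U(H)|$ and $\hat g(H,T)=|\overline U(H)|+|\overline U(H^T)|$. By \eqref{Pc}, $\|d\overline U\|^2\le C\varepsilon^2/N^2$. We use Lemma \ref{apriori} for the square edges, and \eqref{crude} with $\ell^3\le N^2$ for the local ones. This gives
\begin{equation}\label{slow}
\cQ^\circ(g)+\cQ^\circ(\hat g)\le C\varepsilon^2,\qquad \|g\|^2+\|\hat g\|^2\le CN^2.
\end{equation}

Put $p=p_{\rm b}-p_{\rm t}$, $\theta=\tau_1-p$, $\lambda=\varepsilon/N^2$ and $\theta_\lambda=\lambda(\lambda+\cA)^{-1}\theta$. The maximum principle gives $|\theta_\lambda|\le2$, and \eqref{exit} gives $d^*\theta_\lambda=0$. By Corollary \ref{LLN},
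\[
\langle\tau_1,g^2\psi\rangle=(1+o(1))N^2.
\]
We obtain a contradiction by showing that each of the three terms in $\tau_1=p+\theta_\lambda+(\theta-\theta_\lambda)$ contributes $o(N^2)$.

Since $|\cA p|\le\kappa$, identity \eqref{cacc} gives $\cQ(up)\le C\varepsilon^2$. Together with \eqref{slow} it also gives
\[
\cQ(g\theta_\lambda)+\cQ(\hat g\theta_\lambda)\le C\varepsilon.
\]
Apply \eqref{Pb} to $u$, to $up$ and to $g\theta_\lambda$. It shows that on $NK$ each of $gp$ and $g\theta_\lambda$ differs from a function of $H$ alone by a form of norm $o(N)$. But $\sum_Tm_T\psi=o(N^2)$ w.o.p., because $\int v\psi=0$. Hence $\langle p,g^2\psi\rangle$ and $\langle\theta_\lambda,g^2\psi\rangle$ are $o(N^2)$.

For the third term, $d^*\theta_\lambda=0$ and \eqref{defQ} give
\begin{equation}\label{curlterm}
\lambda\langle\theta-\theta_\lambda,g^2\psi\rangle=\sum_{\text{cells}}w\,\curl\theta_\lambda\,\curl(g^2\psi).
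\end{equation}
Let $g^*$ be the maximum of $|\overline U|$ over the configurations of a cell. We claim that
\begin{equation}\label{twocurls}
\sum w\,(g^*\curl\theta_\lambda)^2\le C\varepsilon,\qquad \sum w\,\big(\curl(g^2\psi)/g^*\big)^2\le C\varepsilon^2.
\end{equation}
On a square, $w(\curl f)^2$ is at most twice the energy of $f$ on the two square edges. On either edge, $g^*$ is at most the sum of the two values of $\hat g$, so
\[
g^*|\nabla\theta_\lambda|\le C\big(|\nabla(\hat g\theta_\lambda)|+|\nabla\hat g|\big),\qquad |\nabla(g^2\psi)|\le Cg^*|\nabla g|.
\]
On a local cell, let $l$ be the sum of the two lengths which define it. Then
\[
|g^*\curl\theta_\lambda|\le|\curl(g\theta_\lambda)|+Cl\osc\overline U,\qquad |\curl(g^2\psi)|\le Clg^*\osc\overline U.
\]
Now \eqref{twocurls} follows from \eqref{crude}, \eqref{slow} and the bounds on $\cQ(g\theta_\lambda)$ and $\cQ(\hat g\theta_\lambda)$. By \eqref{curlterm} and the Cauchy--Schwarz inequality, the third term is at most $C\varepsilon^{3/2}/\lambda=C\sqrt\varepsilon\,N^2$.
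\end{proof}

\section{Convergence to the free field -- proof of Theorem \ref{theo2}}\label{sec10}

Fix $\psi\in C_c^\infty(\cD)$, and write $G=G_\psi$. We first prove that
\begin{equation}\label{upper}
\limsup_{N\to\infty}\Var G\le\mathsf G(\psi).
\end{equation}
Put $q=\min_i(1-p_i)$. For a constant $M$, let $\tilde u$ be the form $u_G$ truncated at $\pm Mq$. The forms $1-p_i$ are nonnegative, and $\cA(1-p_i)\ge0$. Truncation at such a form does not increase a Dirichlet energy. Hence $\cQ(\tilde u)\le\cQ(u_G)\le C$.

Next we show that
\begin{equation}\label{trunc}
\lim_{M\to\infty}\limsup_{N\to\infty}|\langle dG,u_G-\tilde u\rangle|=0.
\end{equation}
By Proposition \ref{coercive}, it suffices to show that for each $i$, the states in the support of $dG$ with $1-p_i<\delta$ have mass at most $\varepsilon N^2$ when $\delta=\delta(\varepsilon)$ is small. Here mass is measured by $\langle\cdot,1\rangle$, and we may work in one component of $\cD$.

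By \eqref{exit} and Corollary \ref{LLN}, every test function $\psi'\ge0$ satisfies
\begin{equation}\label{barrier}
\limsup_{N\to\infty}\,\langle dG_{\psi'},1-p_j\rangle\le\int(v-v^j)\psi'
\end{equation}
for each side $j$. By Lemma \ref{potential}(i), there are a side $i'\ne i$ and a square $K'$ in the component on which $v^{i'}\ge(1-\varepsilon)v$. Then \eqref{barrier} shows that, with probability $1-O(\varepsilon)$, we have $1-p_i\ge p_{i'}\ge\frac12$ on at least half of the mass of $NK'$.

The positive form $f=1-p_i+1/N$ satisfies $\cA f=0$ away from the boundary. Test this equation with $\eta^2/f$, where $\eta$ is a smooth function of $x_T/N$ with compact support in $\cD$. This gives the usual logarithmic Caccioppoli inequality, so $\log f$ has bounded energy on compact subsets of $\cD$. Apply \eqref{Pb} to $\log f$ on a connected union of squares which contains $K'$ and the support of $\psi$ in the component. It follows that $\log f$ stays within $O(1)$ of its average, in mean square. With probability $1-O(\varepsilon)$ this average is bounded below by a constant depending only on $\varepsilon$. This proves \eqref{trunc}.

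Let $\tilde U$ be associated with $\tilde u$ as in Section \ref{sec5}. By \eqref{Pa}, along a subsequence the functions $\E\tilde U(Nx)$ converge weakly in $W^{1,3/2}_{\rm loc}(\cD)$ to a function $\phi$. By \eqref{Pb} on boxes of side $\sqrt N$ and by Corollary \ref{LLN},
\[
\langle dG_{\psi'},\tilde u\rangle\to\int v\psi'\phi
\]
for every test function $\psi'$. Hence \eqref{barrier} gives $v|\phi|\le M\min_i(v-v^i)$. Apply \eqref{lower} to boxes of side $\sqrt N$ and average over their positions. By weak lower semicontinuity,
\[
\liminf\cQ(\tilde u)\ge\int_\cD\nabla\phi\cdot\ba\nabla\phi.
\]
Lemma \ref{potential}(ii) now yields
\[
\limsup\big(2\langle dG,\tilde u\rangle-\cQ(\tilde u)\big)\le\mathsf G(\psi).
\]
Since $\Var G=2\langle dG,u_G\rangle-\cQ(u_G)$, estimate \eqref{upper} follows from \eqref{trunc}.

Conversely, let $\phi\in C_c^\infty(\cD)$, and let $u$ be the form \eqref{recovery} built from $\phi(x/N)$. Then
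\[
\sum_Tm_T\,u\,dG\to\Sigma_\phi:=\int v\psi\phi\quad\text{in }L^2,\qquad
\limsup\cQ(u)\le\int\nabla\phi\cdot\ba\nabla\phi+\varepsilon,
\]
where $\varepsilon$ is arbitrarily small. By \eqref{doob}, the supremum of $2\Sigma_\phi-\int\nabla\phi\cdot\ba\nabla\phi$ over such $\phi$ equals $\mathsf G(\psi)$. So \eqref{HS} gives $\liminf\Var G\ge\mathsf G(\psi)$. Thus $\mathsf G(\psi)$ is finite, and $\Var G\to\mathsf G(\psi)$.

Finally, choose $\phi$ within $\varepsilon$ of the supremum. The second part of \eqref{HS} gives
\[
\limsup\E(G-d^*u)^2\le\limsup\big(\Var G-2\langle dG,u\rangle+\cQ(u)\big)\le2\varepsilon.
\]
In particular $\Sigma_\phi=\lim\E[G\,d^*u]=\mathsf G(\psi)+O(\sqrt\varepsilon)$. A move changes $G$ by $O(1/N)$. Therefore, locally uniformly in $t$,
\[
\E\big[e^{itG}d^*u\big]=\langle de^{itG},u\rangle=it\,\E\Big[e^{itG}\sum_Tm_T\,u\,dG\Big]+o(1)=it\,\Sigma_\phi\,\E e^{itG}+o(1).
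\]
Letting $\varepsilon\to0$, we see that the characteristic function $f_N(t)=\E e^{itG}$ satisfies
\[
f_N'(t)=-t\,\mathsf G(\psi)f_N(t)+o(1).
\]
Hence $f_N(t)\to e^{-t^2\mathsf G(\psi)/2}$, and Theorem \ref{theo2} is proved.

\end{document}
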